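# Etingof–Kazhdan quantization at every non-resonant complex parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** Etingof and Kazhdan proved that, for a formal parameter $\hbar$, the Drinfeld category $\mathcal O$ of a symmetrizable Kac–Moody algebra is braided equivalent to category $\mathcal O$ of its quantum group. They expected the same, on rational weights, for every complex $\hbar\notin\pi i\mathbb Q$. We prove this. Under an explicit non-resonance condition, the equivalence extends to all symmetrizable contragredient Lie superalgebras with complex Cartan matrix and complex weights, and to doubles of positively graded Lie bialgebras. Under the same condition, quantization is an equivalence between these Lie bialgebras and connected graded braided Hopf algebras.

## 1. Introduction

### 1.1. Previous results

For formal $\hbar$, Etingof and Kazhdan constructed an invertible quantization functor for Lie bialgebras [EK1, EK2]. In [EK6], using [EG], they identified the quantization of $\mathfrak g(A)$, for $A$ symmetrizable, with the Drinfeld–Jimbo quantum group. They deduced a braided equivalence of categories $\mathcal O$. Geer [G] and Appel–Toledano Laredo [ATL] extended this theory, also for formal $\hbar$.

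For a complex number $\hbar$, the best results known to me are the following.

* Kazhdan and Lusztig [KL] proved the equivalence for finite-dimensional modules over a semisimple Lie algebra when $\hbar\notin\pi i\mathbb Q$; see also [KS, NT]. There are analogues for $\mathfrak{gl}(1|1)$ [B] and $\mathfrak{osp}(1|2n)$ [CMY]. For quantum category $\mathcal O$ in finite type, see [AM].
* For symmetrizable Kac–Moody algebras and $q$ not a root of unity, Tanisaki [T] proved that integrable highest weight modules have the classical characters. Varchenko [V] proved the Drinfeld–Kohno theorem for integrable modules.
* For rational $A$ and rational weights, [EK6, Theorems 4.7 and 4.10] gives a braided tensor functor $F_\hbar$. It exists and preserves simple modules outside an unspecified countable set of $\hbar$. For Kac–Moody algebras it exists for all $\hbar\notin\pi i\mathbb Q$.

After their Theorem 4.10, Etingof and Kazhdan write: "We expect that the functor $F_\hbar$ is an equivalence if $\hbar\notin\pi i\mathbb Q$." To my knowledge this has remained open. It is a special case of Theorem B below.

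### 1.2. Setting

We work with complex superspaces and even morphisms. Koszul signs are suppressed in formulas.

Let $\mathfrak h$ be a finite-dimensional even space with a nondegenerate symmetric form, and let $h_\lambda\in\mathfrak h$ correspond to $\lambda\in\mathfrak h^*$. Fix linearly independent $\alpha_1,\dots,\alpha_n\in\mathfrak h^*$. Put $Q=\sum\mathbb Z\alpha_i$ and $Q_+=\sum\mathbb Z_{\ge0}\alpha_i$. Fix any subgroup $P$ with $Q\subset P\subset\mathfrak h^*$. Let $\Gamma\subset\mathbb C$ be the additive group generated by all $(\beta,\lambda)$ with $\beta\in Q$, $\lambda\in P$.

Fix $\kappa\in\mathbb C^\times$, and put $\hbar=2\pi i\kappa$ and $q^x=e^{\pi i\kappa x}$. Our hypothesis is
$$\kappa\Gamma\cap\mathbb Z=\{0\}.\tag{NR}$$
For rational data, with $P$ the group of all rational weights, (NR) says exactly that $\hbar\notin\pi i\mathbb Q$. For real data and all real weights it holds whenever $|q|\ne1$.

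A *cone* is a set $\lambda-Q_+$ with $\lambda\in P$. The *depth* of $\lambda-\beta$ in it is the height of $\beta$. We count parity as part of a weight, so characters record it. The form, the cones and the order on weights ignore parity.

Let $\mathcal V$ be the category of $P$-graded spaces with finite-dimensional weight spaces, supported in finitely many cones. It has the braiding $\sigma(v\otimes w)=q^{(\lambda,\mu)}w\otimes v$, where $v,w$ have weights $\lambda,\mu$.

**Classical side.** A *triangular algebra* is a Lie superalgebra $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ with an even, supersymmetric, nondegenerate invariant form extending that of $\mathfrak h$. We require that $\mathfrak h$ be abelian and act diagonalizably on $\mathfrak n_\pm$, with weights in $\pm Q_+\setminus\{0\}$ of finite multiplicity.

Let $\mathcal O$ be the category of $\mathfrak h$-diagonalizable $\mathfrak g$-modules whose underlying graded spaces lie in $\mathcal V$. The tensor $\Omega$ inverse to the form acts on tensor products in $\mathcal O$ and commutes with $\mathfrak g$.

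**Quantum side.** A Hopf algebra $H$ in $\mathcal V$ is *connected* if its weights lie in $-Q_+$ and its weight zero part is $\mathbb C1$. For an $H$-comodule $(Z,\rho)$ and an $H$-module $(Z',a)$, put
$$c_{Z,Z'}=(a\otimes1)(1\otimes\sigma_{Z,Z'})(\rho\otimes1).\tag{1}$$
A *Yetter–Drinfeld module* is a module and comodule $Z\in\mathcal V$ satisfying
$$c_{Z,H}\big(h\cdot(z\otimes1)\big)=h\cdot\rho(z)\qquad(h\in H,\ z\in Z).\tag{2}$$
These form a braided tensor category $\mathcal O_H$ with braiding (1); see [HS, §3.4].

**The main example.** Choose parities $p_1,\dots,p_n$. The *contragredient* superalgebra is generated by $\mathfrak h$ and elements $e_i,f_i$ of weights $\pm\alpha_i$ and parity $p_i$, with $[e_i,f_j]=\delta_{ij}h_{\alpha_i}$, modulo the largest ideal meeting $\mathfrak h$ trivially. It is triangular. Every $\mathfrak g(A)$ with $A$ a symmetrizable complex matrix has this form.

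Let $U_q^-\in\mathcal V$ be the free algebra on primitive elements $y_i$ of weight $-\alpha_i$ and parity $p_i$, modulo the radical of the Drinfeld pairing. This is the Nichols algebra of $\bigoplus\mathbb Cy_i$: the unique connected Hopf algebra generated by this space and having no other primitive elements [AS].

By the quantum double construction, $\mathcal O_q:=\mathcal O_{U_q^-}$ is category $\mathcal O$ for $U_q(\mathfrak g)$ with weights in $P$, braided by the $R$-matrix. Explicitly, write $\rho(z)=1\otimes z+\sum y_i\otimes\partial_iz+\cdots$, and put $K_i=q^{h_{\alpha_i}}$ and $E_i=K_i\partial_i$. Then $[E_i,y_j]=\delta_{ij}(K_i-K_i^{-1})$ and $\Delta E_i=E_i\otimes K_i+1\otimes E_i$.

### 1.3. New results

Assume (NR).

**Theorem A.** *Let $\mathfrak g$ be a triangular algebra. The KZ associator $\Phi(\kappa\Omega_{12},\kappa\Omega_{23})$ and the braiding $\mathrm{flip}\circ q^\Omega$ make $\mathcal O$ a braided tensor category $\mathcal O_\kappa$. There is a connected Hopf algebra $H=H(\mathfrak g)$, with underlying graded space $U(\mathfrak n_-)$, and a braided tensor equivalence*
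$$F:\mathcal O_\kappa\longrightarrow\mathcal O_H$$
*that is the identity on underlying graded spaces and linear maps. For $V\in\mathcal O$ there are isomorphisms of graded (co)homology*
$$\operatorname{Tor}^H_k(\mathbb C,FV)\cong\mathrm H_k(\mathfrak n_-,V),\qquad \operatorname{Cotor}_H^k(\mathbb C,FV)\cong\mathrm H^k(\mathfrak n_+,V).\tag{3}$$

**Theorem B.** *Let $\mathfrak g$ be contragredient.*

1. *We have $H(\mathfrak g)\cong U_q^-$. Hence $\mathcal O_\kappa\simeq\mathcal O_q$ as braided tensor categories.*
2. *Suppose $\mathfrak g$ is a Lie algebra and $P$ spans $\mathfrak h^*$, and restrict to purely even modules. Then every tensor functor $\mathcal O_\kappa\to\mathcal O_q$ that is the identity on graded spaces and linear maps is an equivalence. In particular, the functor $F_\hbar$ of* [EK6, Theorem 4.10] *is an equivalence for every $\hbar\notin\pi i\mathbb Q$.*

Define a morphism of triangular algebras $\mathfrak g\to\mathfrak g'$ to be a graded Lie homomorphism $\phi:\mathfrak n_-\to\mathfrak n'_-$ whose transpose $\phi^t:\mathfrak n'_+\to\mathfrak n_+$ is also a Lie homomorphism. This is a category of graded Lie bialgebras (§7.1).

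**Theorem C.** *The assignment $\mathfrak g\mapsto H(\mathfrak g)$ is an equivalence from the category of triangular algebras to the category of connected Hopf algebras in $\mathcal V$.*

Section 6 gives consequences for simple characters, KZ monodromy and Nichols algebras.

For rational data and all rational weights, the hypothesis of Theorem B is sharp. Indeed, if $\kappa\in\mathbb Q^\times$, choose $\lambda$ with $\kappa(\lambda,\alpha_1)=1$. Then $\lambda-\alpha_1$ is a weight of the classical simple module $L(\lambda)$ but not of the quantum one $L_q(\lambda)$. So no weight-preserving equivalence exists. For general $P$ we do not claim that (NR) is necessary.

We build $H$ by Ševera's version [S] of the Etingof–Kazhdan construction. For formal $\hbar$, the maps it requires are invertible because they are invertible modulo $\hbar$. The main new step is to prove invertibility, and then the equivalence, at each non-resonant value. Both proofs rest on Lemma 1.

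From now on we divide the form on $\mathfrak g$ by $\kappa$. Thus **$\kappa=1$ and $\Gamma\cap\mathbb Z=\{0\}$.**

## 2. The Drinfeld category

Call an operator on a finite-dimensional space *non-resonant* if no two of its eigenvalues differ by a nonzero integer. For non-resonant $A,B$, the equation
$$\psi'(z)=\Big(\frac Az+\frac B{z-1}\Big)\psi(z)\tag{4}$$
has unique fundamental solutions $G_0=g_0(z)z^A$ and $G_1=g_1(z)(1-z)^B$ on $(0,1)$ such that $g_0$ is holomorphic on $\mathbb C\setminus[1,\infty)$, $g_1$ is holomorphic on $\mathbb C\setminus(-\infty,0]$, and $g_0(0)=g_1(1)=1$. Put $\Phi(A,B)=G_1^{-1}G_0$.

We use the following standard facts [D, NT].

* Any linear map intertwining two non-resonant pairs intertwines the corresponding operators $\Phi$.
* If $A$ and $B$ commute, then $\Phi(A,B)=1$.
* If $Z$ commutes with $A$ and $B$, and $B+Z$ is non-resonant, then $\Phi(A,B+Z)=\Phi(A,B)$. (Multiply solutions by $(1-z)^Z$.)
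* The function $t\mapsto\Phi(tA,tB)$ is holomorphic off the discrete set where $tA$ or $tB$ is resonant. Its Taylor series at $0$ is Drinfeld's formal KZ associator.

**Lemma 1.** *Suppose all eigenvalues of $A$, $B$ and $A+B$ lie in $\Gamma$. If $Au=0$ and $B\Phi(A,B)u=0$, then $\Phi(A,B)u=u$.*

*Proof.* Put $w=\Phi(A,B)u$. The solution $\psi=G_0u=G_1w$ equals both $g_0u$ and $g_1w$, so it is entire. By (4), $|\psi'|\le\mathrm{const}\cdot|\psi|/|z|$ for large $|z|$. Thus $\psi$ has polynomial growth and is a polynomial.

If $\psi\ne0$ has degree $d$, then (4) shows that its leading coefficient is an eigenvector of $A+B$ with eigenvalue $d$. Hence $d\in\Gamma\cap\mathbb Z=\{0\}$. So $\psi$ is constant, and $u=\psi(0)=\psi(1)=w$. ∎

Every object of $\mathcal O$ or $\mathcal O_H$ is a finite direct sum of objects supported in single cosets of $Q$. Each summand is supported in a single cone.

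**Lemma 2.** *If $V,W\in\mathcal O$ are supported in $\lambda+Q$ and $\mu+Q$, then the eigenvalues of $\Omega$ on $V\otimes W$ lie in $(\lambda,\mu)+\Gamma$.*

*Proof.* Write $\Omega=\Omega^0+r+r^{21}$, where $\Omega^0\in\mathfrak h\otimes\mathfrak h$ and $r=\sum f_a\otimes e_a$ for dual bases of $\mathfrak n_-$ and $\mathfrak n_+$. Put $T=\sum f_ae_a$. We first show that $T$ has eigenvalues in $\Gamma$ on every $V\in\mathcal O$.

Let $x\in\mathfrak n_-$ have weight $-\beta$. In the identity $x\cdot\Omega=0$, take the components whose second leg lies in $\mathfrak h\oplus\mathfrak n_+$. They give $x\cdot r\in-x\otimes h_\beta+\mathfrak n_-\otimes\mathfrak n_-$. Therefore
$$Tx\in xT+xh_\beta+\mathfrak n_-\mathfrak n_-.$$
Also $TV\subset\mathfrak n_-V$. So $T$ preserves the filtration $\mathfrak n_-^kV$, which is finite on each weight space. Let $v$ be a weight vector and let $x_j\in\mathfrak n_-$ have weight $-\beta_j$. Modulo $\mathfrak n_-^{k+1}V$, the operator $T$ multiplies $x_1\cdots x_kv$ by
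$$\sum_j\big(\beta_j,\operatorname{wt}(x_{j+1}\cdots x_kv)\big)\in\Gamma.$$
This proves the claim.

Let $C$ act on vectors of weight $\nu$ as $(\nu,\nu)+2T$. Then
$$2\Omega=C_{V\otimes W}-(C_V\otimes1+1\otimes C_W).$$
The module endomorphism $\Omega$ commutes with $C_{V\otimes W}$, so the two operators on the right commute. On the weight space $\xi$ of $V\otimes W$, every eigenvalue of $2\Omega$ therefore lies in
$$(\xi,\xi)-(\nu,\nu)-(\nu',\nu')+2\Gamma=2(\nu,\nu')+2\Gamma$$
for some weights $\nu$ of $V$ and $\nu'$ of $W$ with sum $\xi$. Finally, $(\nu,\nu')\in(\lambda,\mu)+\Gamma$. ∎

By Lemma 2, $\Phi(\Omega_{12},\Omega_{23})$ is defined on each weight space of a product of three modules supported in single cosets. Extend it additively, and put $c=\mathrm{flip}\circ e^{\pi i\Omega}$.

With $t\Omega$ in place of $\Omega$, the pentagon and hexagon identities hold as formal series in $t$ [D]. On a fixed weight space, their two sides are holomorphic off a discrete set that contains neither $0$ nor $1$. So they hold at $t=1$. This defines the braided tensor category $\mathcal O_\kappa$.

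In categorical formulas we omit associators and sometimes write $XY$ for $X\otimes Y$. In computations with vectors we display $\Phi$.

## 3. The invertibility theorem

Let $M(\lambda)$ be the Verma module, with highest vector $v_\lambda$. Let $\nabla(\lambda)$ be the graded module coinduced from the character $\lambda$ of $\mathfrak n_-\oplus\mathfrak h$. As an $\mathfrak n_+$-module it is the graded dual of $U(\mathfrak n_+)$, and it has the same character as $M(\lambda)$. Put $M=M(0)$.

We will repeatedly use a standard fact. If $K$ is a Hopf algebra, possibly braided, and $X$ is a $K$-module, then $K\otimes X$ with the diagonal action is free on $1\otimes X$. Dually, if $X$ is a comodule, then $K\otimes X$ is cofree.

Let $\Delta:M(\lambda+\mu)\to M(\lambda)\otimes M(\mu)$ send $v_{\lambda+\mu}$ to $v_\lambda\otimes v_\mu$. As a linear map it is the coproduct of $U(\mathfrak n_-)$. Let $\epsilon:M\to\mathbb C$ be the counit. Evaluation on highest vectors shows that $\Omega\Delta=(\lambda,\mu)\Delta$, and that $(M,\Delta,\epsilon)$ is a cocommutative coalgebra in $\mathcal O_\kappa$.

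Put $\Pi X=X/\mathfrak n_-X\in\mathcal V$, and let $\Pi_2:\Pi(XY)\to\Pi X\otimes\Pi Y$ be the projection. Projection of a tensor product of modules to the product of these quotients intertwines each $\Omega_{ij}$ with $\Omega^0_{ij}$. It therefore intertwines $\Phi$ with $1$, and $c$ with $\sigma$. So $\Pi:\mathcal O_\kappa\to\mathcal V$ is a braided comonoidal functor.

**Lemma 3.** *The solutions $x\in M(\lambda)\otimes M(\mu)$ of*
$$\Phi(\Delta\otimes1)x=(1\otimes\Delta)x\quad\text{in }M(\lambda)\otimes M\otimes M(\mu)$$
*form the submodule $\Delta M(\lambda+\mu)$.*

*Proof.* The solutions form a submodule containing $v_\lambda\otimes v_\mu$. Conversely, let $x$ be a solution. Apply Lemma 1 with $A=\Omega_{12}$, $B=\Omega_{23}$ and $u=(\Delta\otimes1)x$. Each of $A$, $B$ and $A+B$ is the action of $\Omega$ between $M$ and another module, so Lemma 2 gives the eigenvalue hypothesis. Also $Au=0$ and $B\Phi u=B(1\otimes\Delta)x=0$.

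We obtain the undeformed equation $(\Delta\otimes1)x=(1\otimes\Delta)x$ in $U(\mathfrak n_-)^{\otimes3}$. Applying the counit to the first factor gives $x=\Delta((\epsilon\otimes1)x)$. ∎

**Proposition 4.** *For all $X,Y\in\mathcal O_\kappa$, the map*
$$\tau_{X,Y}=\Pi_2\circ\Pi(1\otimes\Delta\otimes1):\ \Pi(XMY)\longrightarrow\Pi(XM)\otimes\Pi(MY)$$
*is bijective.*

*Proof.* By freeness over $U(\mathfrak n_-)$, both sides have character $\operatorname{ch}X\operatorname{ch}Y$. So it suffices to prove surjectivity. We may assume that $X$ and $Y$ are each supported in a cone.

Put $N=XM$ and $N'=MY$. They are right and left $M$-comodules in $\mathcal O_\kappa$, with coactions $\rho_N,\rho_{N'}$ induced by $\Delta$. The morphism $1\otimes\Delta\otimes1:XMY\to NN'$ is split injective. By coassociativity, its image $I$ lies in the kernel of
$$D=\rho_N\otimes1-1\otimes\rho_{N'}:\ NN'\to NMN'.$$

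Let $N_i\subset N$ be the submodule generated by all vectors of depth at most $i$. Since $N$ is free on $X\otimes v_0$, the quotient $N_i/N_{i-1}$ is a direct sum of Verma modules. Its space of highest vectors is the depth $i$ part of $X$.

Every vector of depth at most $i$ in $NM$ lies in $N_i\otimes M$, so $\rho_N(N_i)\subset N_i\otimes M$. By the counit axiom, the induced map on $N_i/N_{i-1}$ sends a highest vector $v$ to $v\otimes v_0$. Thus it equals $\Delta$ on each Verma summand. Filter $N'$ in the same way.

Give $NN'$ and $NMN'$ the total filtrations, which are finite on each weight space. By naturality of the associator, $D$ is filtered, and $\operatorname{gr}D$ is a direct sum of the maps $\Phi(\Delta\otimes1)-1\otimes\Delta$ of Lemma 3. Hence
$$\operatorname{gr}I\subset\bigoplus\Delta M(\nu+\nu'),$$
where the sum runs over pairs of Verma summands $M(\nu)$ of $\operatorname{gr}N$ and $M(\nu')$ of $\operatorname{gr}N'$. Both sides have character $\operatorname{ch}X\operatorname{ch}M\operatorname{ch}Y$, so they are equal.

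In particular, $\operatorname{gr}I$ contains all the vectors $v_\nu\otimes v_{\nu'}$. Filter $\Pi N\otimes\Pi N'$ by depth. Then the projection $I\to\Pi N\otimes\Pi N'$ is surjective on associated graded spaces, and so it is surjective. ∎

## 4. The Hopf algebra and the functor

Put $FX=\Pi(MX)$. The map $x\mapsto[v_0\otimes x]$ identifies $F$ with the forgetful functor to $\mathcal V$. The coalgebra $M$ gives $F$ the comonoidal structure
$$J_{X,Y}=\Pi_2\circ\Pi\big((1\otimes c_{M,X}\otimes1)(\Delta\otimes1\otimes1)\big):\ F(XY)\to FX\otimes FY.$$
Naturality of the braiding gives
$$J_{X,Y}=\big(\Pi(c_{M,X})^{-1}\otimes1\big)\,\tau_{X,Y}\,\Pi(c_{M,X}\otimes1).$$
So $J$ is invertible by Proposition 4.

We use the following result.

**Theorem** (Ševera [S, Theorem 1]). *Let $M$ be a cocommutative coalgebra in a braided category, and let $\Pi$ be a braided comonoidal functor. Suppose the counit $\Pi M\to\mathbf 1$ and all the maps $\tau_{X,Y}$ are invertible. Then $\Pi(MM)$ is a Hopf algebra. Its coalgebra structure is inherited from $M\otimes M$, its product is $\Pi(1\otimes\epsilon\otimes1)\tau_{M,M}^{-1}$, and its unit is $\Pi(\Delta)$.*

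We obtain a connected Hopf algebra $H=FM$ on the graded space $U(\mathfrak n_-)$, with $\Delta_H=J_{M,M}F(\Delta)$. Write $H_+$ for its augmentation ideal. The next statement is indicated in a remark in [S, §3]; we give a proof.

**Proposition 5.** *The functor $(F,J)$ lifts to a braided tensor functor $\mathcal O_\kappa\to\mathcal O_H$.*

*Proof.* **The action.** Define
$$a_X=F(\epsilon\otimes1)\,\tau_{M,X}^{-1}:\ H\otimes FX\to FX.$$
Iterating $\tau$ identifies $\Pi(MMMX)$ with $H\otimes H\otimes FX$. Under this identification both iterated products become $\Pi(1\otimes\epsilon\otimes\epsilon\otimes1)$, so the action is associative. It is unital because $\tau_{M,X}\Pi(\Delta\otimes1)$ sends $x$ to $1\otimes x$.

The maps $1\otimes\epsilon:MM\to M$ and $1\otimes\Delta:MM\to MMM$ are coalgebra maps, the latter by cocommutativity. Since $\Pi$ is braided, $F(\epsilon\otimes1)$ and $\tau_{M,X}$ are comonoidal transformations of functors of $X$. Here $X\mapsto H\otimes FX$ has the comonoidal structure $(1\otimes\sigma\otimes1)(\Delta_H\otimes J)$. Hence $a_X$ is comonoidal, which says exactly that $J$ is $H$-linear.

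**The braiding.** Put $R_{X,Y}=J_{Y,X}F(c_{X,Y})J_{X,Y}^{-1}$. These maps are natural and $H$-linear. They satisfy the hexagon identities when tensor products are identified by $J$.

Let $p_Y=\Pi(\epsilon\otimes1):FY\to\Pi Y$. The definition of $J$ gives
$$(1\otimes p_Y)J_{X,Y}=\Pi_2,\qquad(p_Y\otimes1)J_{Y,X}=\Pi_2\,\Pi(c_{M,Y}\otimes1).$$
Now $c_{MX,Y}=(c_{M,Y}\otimes1)(1\otimes c_{X,Y})$, and $\Pi$ is braided. It follows that
$$(p_Y\otimes1)R_{X,Y}=\sigma\,(1\otimes p_Y).\tag{5}$$
The first of the two formulas also gives
$$\tau_{M,Y}=(1\otimes p_{MY})\,J_{M,MY}\,F(\Delta\otimes1).$$
Apply naturality of $R$, the hexagon, and (5) to these three factors, from right to left. The result is
$$(\tau_{M,Y}\otimes1)R_{X,MY}=(1\otimes\sigma)(R_{X,M}\otimes1)(1\otimes\tau_{M,Y}).$$
Naturality with respect to $\epsilon\otimes1:MY\to Y$ now yields
$$R_{X,Y}(1\otimes a_Y)=(a_Y\otimes1)(1\otimes\sigma)(R_{X,M}\otimes1).\tag{6}$$

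**The coaction.** Define $\rho(x)=R_{X,M}(x\otimes1)\in H\otimes FX$. Naturality with respect to $\Delta$, the hexagon and $\Delta_H1=1\otimes1$ show that $\rho$ is coassociative. Naturality with respect to $\epsilon$ shows that it is counital.

Evaluating (6) at $1\in H$ shows that $R_{X,Y}$ is given by formula (1). Condition (2) then follows from the $H$-linearity of $R_{X,M}$. Finally, the hexagon for $R_{XY,M}$, evaluated at $1\in H$ and combined with (1), says that $J$ is a comodule map. ∎

## 5. Proof of Theorem A

### 5.1. Verma and dual Verma modules

**Lemma 6.** *The map $p_X$ induces an isomorphism $FX/H_+FX\cong\Pi X$. In particular, $FM(\lambda)$ is generated by its highest vector.*

*Proof.* Consider the complex
$$\cdots\to M^{\otimes3}X\to M^{\otimes2}X\to MX\to X\to0,\tag{7}$$
whose differentials are alternating sums of counits. It is exact, with linear contracting homotopy $v_0\otimes-$. Since $\Pi$ is right exact, $\Pi X$ is the coequalizer of the two counit maps $\Pi(MMX)\to FX$. Under $\tau_{M,X}$ these maps become $a_X$ and $\epsilon_H\otimes1$. This proves the first assertion. The second follows by induction on depth. ∎

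For $Z\in\mathcal O_H$ put $Z^{\mathrm{co}}=\{z:\rho(z)=1\otimes z\}$. Every vector of maximal weight lies in $Z^{\mathrm{co}}$.

**Lemma 7.** *The space $(F\nabla(\lambda))^{\mathrm{co}}$ is the highest weight line. Hence every nonzero subobject of $F\nabla(\lambda)$ contains this line.*

*Proof.* Put $V=\nabla(\lambda)$ and consider the morphism
$$\theta=(c_{MV,M}\,c_{M,MV}-1)\,\Phi\,(\Delta\otimes1):\ M\otimes V\to M\otimes(M\otimes V).$$
We bound its kernel from both sides.

*Upper bound.* Put $A=\Omega_{12}$ and $B=-\Omega_{12}-\Omega_{13}$. By Lemma 2, the eigenvalues of $A$, $B$ and $A+B=-\Omega_{13}$ lie in $\Gamma$. The double braiding in $\theta$ is $e^{-2\pi iB}$. The entire function $(e^{-2\pi ix}-1)/x$ has no zero in $\Gamma$, so
$$\ker(e^{-2\pi iB}-1)=\ker B.$$
Moreover $\Omega_{23}-B=\Omega_{12}+\Omega_{13}+\Omega_{23}$ commutes with $A$ and $B$. Thus $\Phi=\Phi(A,B)$.

Let $x\in\ker\theta$ and $u=(\Delta\otimes1)x$. Then $Au=0$ and $B\Phi u=0$. Lemma 1 gives $Bu=0$, hence $\Omega_{13}u=0$. So $\ker\theta$ lies in the kernel of the module map $\Theta=\Omega_{13}(\Delta\otimes1)$.

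Over $U(\mathfrak n_-)$, the source of $\Theta$ is free on $v_0\otimes V$, and its target is free on $M\otimes v_0\otimes V$. The map $\Theta$ sends the first generating space into the second:
$$\Theta(v_0\otimes v)=\sum_af_av_0\otimes v_0\otimes e_av.$$
Therefore $\ker\Theta$ is free on $v_0\otimes V^{\mathfrak n_+}$. Since $V^{\mathfrak n_+}$ is the highest line, we get, coefficientwise,
$$\operatorname{ch}\ker\theta\le e^\lambda\operatorname{ch}M.$$

*Lower bound.* By Proposition 5, $J$ identifies $F\theta$ with
$$(c^2-1)(\Delta_H\otimes1):\ FM\otimes FV\to FM\otimes(FM\otimes FV).$$
Let $z\in(FV)^{\mathrm{co}}$. Then $1\in FM$ and $1\otimes z$ are both coinvariant. On coinvariant vectors the braiding (1) equals $\sigma$, and $1$ has weight zero. So $1\otimes z\in\ker F\theta$.

This kernel is an $H$-submodule, and $FM\otimes FV$ is $H$-free on $1\otimes FV$. Hence
$$\operatorname{ch}\ker\theta=\operatorname{ch}\ker F\theta\ge\operatorname{ch}M\cdot\operatorname{ch}(FV)^{\mathrm{co}}.$$
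As $(FV)^{\mathrm{co}}$ contains the highest line, the two bounds show that it equals this line. ∎

### 5.2. A criterion for equivalence

The next lemma is a version of a familiar principle for highest weight categories: an exact functor matching both the standard and the costandard objects is an equivalence.

**Lemma 8.** *Let $G:\mathcal O\to\mathcal O_H$ be a functor that is the identity on graded spaces and linear maps. Suppose that for every $\lambda$:*

* *(a) $GM(\lambda)$ is generated by its highest vector;*
* *(b) every nonzero subobject of $G\nabla(\lambda)$ contains its highest vector.*

*Then $G$ is an isomorphism of categories.*

*Proof.* It suffices to treat the objects supported in a fixed cone $\Lambda$.

**The classical algebra.** Form an algebra $\mathbf U$ from $U(\mathfrak g)$ by replacing $U(\mathfrak h)$ with orthogonal weight idempotents $1_\mu$, and setting $1_\mu=0$ for $\mu\notin\Lambda$. The objects of $\mathcal O$ supported in $\Lambda$ are the graded $\mathbf U$-modules with finite-dimensional weight spaces.

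By its universal property, $\mathbf U1_\mu$ is induced from the $(\mathfrak h\oplus\mathfrak n_+)$-module $U(\mathfrak n_+)1_\mu/(\text{weights outside }\Lambda)$. Put $m(\gamma)=\dim U(\mathfrak n_-)[\gamma]=\dim H[\gamma]$. The PBW theorem gives
$$\dim1_\nu\mathbf U1_\mu=\sum_{\xi\in\Lambda}m(\nu-\xi)\,m(\mu-\xi)<\infty.\tag{8}$$

**The quantum algebra.** A coaction of $H$ on an object of $\mathcal V$ amounts to an action of the graded dual $H^*$ by raising operators. Define $\mathbf U_H$ in the same way as $\mathbf U$, with generators from $H$ and $H^*$. Its relations are the module and comodule axioms and (2). It describes the objects of $\mathcal O_H$ supported in $\Lambda$.

The left side of (2) is $\rho(hz)$ plus terms involving $\rho(h'z)$ with $h'$ of smaller height. By induction on the height of $h$, every product $\eta h1_\mu$ with $\eta\in H^*$ is a linear combination of products $h'\eta'1_\mu$. Hence $\dim1_\nu\mathbf U_H1_\mu$ is at most the number (8).

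**Comparison.** For $x\in1_\nu\mathbf U_H1_\mu$, let $\varphi(x)\in1_\nu\mathbf U1_\mu$ be the result of applying $x$ to $1_\mu\in G(\mathbf U1_\mu)$. By naturality, $x$ acts on every $GV$ as $\varphi(x)$ acts on $V$. So $\varphi:\mathbf U_H\to\mathbf U$ is a homomorphism, and $G$ is restriction along it. By the dimension bound, it remains to show that the image $\mathbf S$ of $\varphi$ is all of $\mathbf U$.

Put $I_\xi=\sum_{\zeta>\xi}\mathbf U1_\zeta\mathbf U$. Then $\mathbf U1_\xi/I_\xi1_\xi=M(\xi)$. So (a) gives
$$\mathbf U1_\xi\subset\mathbf S1_\xi+I_\xi.$$
By PBW, the action into the highest line identifies $1_\xi\mathbf U/1_\xi I_\xi$ with the graded dual of $\nabla(\xi)$. By (b), no nonzero weight vector of $\nabla(\xi)$ is killed by $1_\xi\mathbf S$. So
$$1_\xi\mathbf U\subset1_\xi\mathbf S+I_\xi.$$
Multiplying these inclusions gives $\mathbf U1_\xi\mathbf U\subset\mathbf S+I_\xi$. Induction on the depth of $\xi$ gives $\mathbf U1_\xi\mathbf U\subset\mathbf S$ for all $\xi$. Thus $\mathbf S=\mathbf U$. ∎

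Proposition 5 and Lemmas 6–8 show that $F$ is a braided tensor equivalence.

### 5.3. Homology and cohomology

The complex (7) with $X=V$ is a $U(\mathfrak n_-)$-free resolution of $V$. Its image under $F$ is an $H$-free resolution of $FV$, because $F(MY)\cong H\otimes FY$. Lemma 6 now gives the first isomorphism in (3).

A vector of weight $\mu$ lies in $V^{\mathfrak n_+}$ if and only if the subobject it generates has no weight greater than $\mu$. By the reordering rule in the proof of Lemma 8, the same condition characterizes $(FV)^{\mathrm{co}}$. Since $V$ and $FV$ have the same subobjects,
$$(FV)^{\mathrm{co}}=V^{\mathfrak n_+}.\tag{9}$$

Put $\nabla=\nabla(0)$. The coaction followed by projection to the highest line is a comodule map $F\nabla\to H$, where $H$ is the regular comodule. It is injective by Lemma 7, and so bijective by characters.

The inclusion $\mathbb C\subset\nabla$ gives a resolution
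$$0\to V\to\nabla V\to\nabla^{\otimes2}V\to\cdots$$
dual to (7). Its terms $\nabla^{\otimes k}V$, $k\ge1$, are cofree over $U(\mathfrak n_+)^*$, and their images under $F$ are cofree over $H$. So (9) gives the second isomorphism in (3). This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B, and consequences

**Part 1.** Apply (3) with $V=\mathbb C$ and $k=1$:
$$H_+/H_+^2\cong\mathfrak n_-/[\mathfrak n_-,\mathfrak n_-],\qquad\operatorname{Prim}H\cong(\mathfrak n_+/[\mathfrak n_+,\mathfrak n_+])^*.$$
For contragredient $\mathfrak g$, both spaces are concentrated in height one. So $H$ is generated by its height one part and has no other primitive elements. This part has a basis with weights $-\alpha_i$ and parities $p_i$. Hence $H\cong U_q^-$.

**Part 2.** For a Lie algebra, the preceding arguments apply equally to the categories of purely even modules. Let $G$ be a functor as in the statement, and put $G'=F^{-1}G$. The module $G'L(\nu)$ has the character of $L(\nu)$, so it has $L(\nu)$ as a subquotient. Thus $G'L(\nu)\cong L(\nu)$.

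Fix $\lambda\in P$ and $d\ge0$. The Shapovalov determinants of $\mathfrak g$ are nonzero polynomials on $\mathfrak h^*$ [KK], and $P$ is Zariski dense. So we can choose $\nu\in P$ such that $M(\nu)$, $L(\nu)$ and $\nabla(\nu)$ coincide up to depth $d$.

Put $W=L(\nu)\otimes L(\lambda-\nu)$. Since $G'$ is a tensor functor, $G'W\cong W$. There are maps
$$M(\lambda)\to W\to\nabla(\lambda)$$
that are nonzero on highest lines, and they are unique up to scalars. Up to depth $d$, the first is injective: project the second tensor factor to its highest line. Up to depth $d$, the second is surjective: restrict it to $L(\nu)\otimes v_{\lambda-\nu}$.

The universal properties also give maps $M(\lambda)\to G'M(\lambda)$ and $G'\nabla(\lambda)\to\nabla(\lambda)$ that are nonzero on highest lines. By uniqueness, the composites
$$M(\lambda)\to G'M(\lambda)\to G'W\cong W,\qquad W\cong G'W\to G'\nabla(\lambda)\to\nabla(\lambda)$$
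are respectively injective and surjective up to depth $d$. Since $d$ is arbitrary and characters agree, $G'M(\lambda)\cong M(\lambda)$ and $G'\nabla(\lambda)\cong\nabla(\lambda)$. Thus $G=FG'$ satisfies the hypotheses of Lemma 8. ∎

In the next corollary we restore the parameter $\kappa$.

**Corollary 9.** *Let $\mathfrak g$ be a contragredient superalgebra, and assume* (NR).

1. *For every $\lambda\in P$, we have $\operatorname{ch}L_q(\lambda)=\operatorname{ch}L(\lambda)$.*
2. *For every $V\in\mathcal O$, the monodromy representation of the KZ system*
$$\frac{\partial\psi}{\partial z_i}=\kappa\sum_{j\ne i}\frac{\Omega_{ij}\psi}{z_i-z_j}$$
*on a weight space of $V^{\otimes m}$ is isomorphic to the $R$-matrix representation of the braid group on the corresponding weight space of $(FV)^{\otimes m}$.*

*Proof.* The equivalence $F$ preserves simple objects, characters and braid group actions. The braid group action in the Drinfeld category is the KZ monodromy, as in [EK6, Corollary 4.4]. ∎

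For rational $A$ and rational weights, this replaces the unspecified countable exceptional set of [EK6, Corollaries 4.8 and 4.9] by $\pi i\mathbb Q$. No integrability or non-criticality assumption on the weights is needed.

**Corollary 10.** *Let $(q_{ij})_{1\le i,j\le n}$ be a matrix of nonzero complex numbers. Suppose the multiplicative group $\mathsf G$ generated by all $q_{ij}q_{ji}$, including $i=j$, is torsion-free. Then the Nichols algebra with diagonal braiding $(q_{ij})$ has the same $\mathbb Z^n$-graded Hilbert series as $U(\mathfrak n_-)$ for a contragredient Lie superalgebra, described in the proof.*

*Proof.* The group $\mathsf G$ is free abelian. Choose a homomorphism $\ell:\mathsf G\to\mathbb C$ with $e^{2\pi i\ell(g)}=g$. Put $b_{ij}=\ell(q_{ij}q_{ji})$, and define $p_i$ by $q_{ii}=(-1)^{p_i}e^{\pi ib_{ii}}$.

Take the contragredient superalgebra with $(\alpha_i,\alpha_j)=b_{ij}$ and these parities. Take $P=Q$ and $\kappa=1$. Then $\Gamma=\ell(\mathsf G)$ meets $\mathbb Z$ only in $0$, so Theorem B applies.

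The braiding $(-1)^{p_ip_j}e^{\pi ib_{ij}}$ has the same diagonal entries and the same products $q_{ij}q_{ji}$ as the given one. The two Nichols algebras therefore differ by a cocycle twist and have the same Hilbert series [AS]. ∎

## 7. Proof of Theorem C

### 7.1. Triangular algebras as Lie bialgebras

Write $x\wedge y=x\otimes y-y\otimes x$. Given a triangular algebra, put $\mathfrak n=\mathfrak n_-$, and let $\delta:\mathfrak n\to\Lambda^2\mathfrak n$ be the transpose of the bracket of $\mathfrak n_+$. For $x,y\in\mathfrak n$ and $e,e'\in\mathfrak n_+$, invariance and the Jacobi identity give
$$([x,y],[e,e'])=([x,e],[y,e'])-([x,e'],[y,e]).$$
Separate the $\mathfrak h$-components on the right. For $x,y$ of weights $-\beta,-\gamma$, the identity becomes
$$\delta[x,y]=x\cdot\delta y-y\cdot\delta x+(\beta,\gamma)\,x\wedge y.\tag{10}$$
Thus $\mathfrak n$ is a braided Lie bialgebra in the sense of Majid [M].

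Conversely, let $\mathfrak n\in\mathcal V$ have weights in $-Q_+\setminus\{0\}$, and let it carry a graded Lie bracket and Lie cobracket satisfying (10). On $\mathfrak b=\mathfrak h\ltimes\mathfrak n$ put
$$\delta_{\mathfrak b}(\mathfrak h)=0,\qquad\delta_{\mathfrak b}(x)=\delta x+\tfrac12h_\beta\wedge x\quad(x\in\mathfrak n[-\beta]).$$
Equation (10) is exactly the cocycle condition for $\delta_{\mathfrak b}$, so $\mathfrak b$ is a Lie bialgebra. In its graded Drinfeld double, the elements $\frac12h_\xi-\xi$ with $\xi\in\mathfrak h^*$ are central. Their orthogonal complement is a triangular algebra, in which $\frac12h_\xi+\xi$ plays the role of $h_\xi$.

So the category of triangular algebras is equivalent to the category $\mathsf L$ of such $\mathfrak n$, with morphisms the graded maps preserving bracket and cobracket. We write $H(\mathfrak n)$ for $H(\mathfrak g)$.

### 7.2. Functoriality

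**Lemma 11.** *If $\phi:\mathfrak n\to\mathfrak n'$ is a morphism in $\mathsf L$, then the linear map $U\phi:U(\mathfrak n)\to U(\mathfrak n')$ is a Hopf algebra map $H(\mathfrak n)\to H(\mathfrak n')$.*

*Proof.* Let $x\in\mathfrak n[-\beta]$ and $e'\in\mathfrak n'_+[\gamma]$. Invariance of the forms gives
$$[e',\phi x]=\phi[\phi^te',x]\ \ (\gamma<\beta),\qquad[e',\phi x]=[\phi^te',x]\ \ (\gamma=\beta),\qquad\phi^t[e',\phi x]=[\phi^te',x]\ \ (\gamma>\beta).$$
In all other cases both brackets vanish. Regard $U\phi$ as a map $M\to M'$. Induction on the height of $m\in M$ gives
$$e'\cdot U\phi(m)=U\phi(\phi^te'\cdot m).$$
Hence the tensor powers of $U\phi$ intertwine all the operators $\Omega_{ij}$. They therefore intertwine the associators and braidings on tensor powers of $M$ and $M'$. They also commute with $\Delta$ and $\epsilon$, and descend to the quotients $\Pi$. All the structure maps of $H$ are built from these. ∎

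Using PBW symmetrization, we regard $H(\mathfrak n)$ as a Hopf structure on the symmetric algebra $\operatorname{Sym}\mathfrak n$. A morphism $\phi$ then acts as $\operatorname{Sym}\phi$. In particular, the functor is faithful.

### 7.3. Truncations

Let $\mathsf L_d$ be the category of *$d$-truncated* objects. These are graded spaces in heights $1,\dots,d$, with the operations given, and the axioms of $\mathsf L$ imposed, in total height at most $d$. Define the category $\mathsf H_d$ of $d$-truncated connected bialgebras in the same way. Connected bialgebras automatically have antipodes.

Every $\mathfrak t\in\mathsf L_d$ has a functorial extension $\tilde{\mathfrak t}\in\mathsf L$. To construct it, take the Lie algebra generated by $\mathfrak t$ with the given brackets as relations. Its part of height at most $d$ is $\mathfrak t$. The formula for $\delta_{\mathfrak b}$ on generators extends to a cocycle on $\mathfrak h\ltimes\tilde{\mathfrak t}$, because it respects the relations by (10). The co-Jacobiator of a cocycle is again a cocycle. It vanishes on generators, so it vanishes identically.

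For $\mathfrak n\in\mathsf L$, the canonical map $\widetilde{\mathfrak n_{\le d}}\to\mathfrak n$ is a morphism in $\mathsf L$. By Lemma 11, $H(\mathfrak n)_{\le d}$ therefore depends only on $\mathfrak n_{\le d}$. We obtain faithful functors
$$\mathcal Q_d:\mathsf L_d\to\mathsf H_d,\qquad\mathfrak t\mapsto H(\tilde{\mathfrak t})_{\le d},$$
compatible with truncation.

### 7.4. Induction on the height

We prove that every $\mathcal Q_d$ is an equivalence. The case $d=0$ is trivial. Assume the statement for $d-1$. We describe extensions by one height as factorizations of a linear map, in the manner of MacPherson–Vilonen gluing.

**Extensions as factorizations.** Let $\mathfrak t\in\mathsf L_{d-1}$. A subscript $d$ will denote the part of height $d$. Using the Chevalley–Eilenberg differentials of the bracket and the cobracket, put
$$C=\operatorname{coker}(\Lambda^3\mathfrak t\to\Lambda^2\mathfrak t)_d,\qquad K=\ker(\Lambda^2\mathfrak t\to\Lambda^3\mathfrak t)_d,\qquad S=(\operatorname{Sym}^{\ge2}\mathfrak t)_d.$$
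To extend $\mathfrak t$ by a graded space $X$ in height $d$, we must give a bracket into $X$ and a cobracket out of $X$. The Jacobi and co-Jacobi identities say that these are maps $C\to X\to K$. Equation (10) prescribes their composite $\omega:C\to K$, which is well defined because an extension exists. Thus the extensions of $\mathfrak t$ are exactly the factorizations of $\omega$.

Similarly, put $B=\mathcal Q_{d-1}(\mathfrak t)$. Using the bar and cobar differentials, put
$$C'=\operatorname{coker}(B_+^{\otimes3}\to B_+^{\otimes2})_d,\qquad K'=\ker(B_+^{\otimes2}\to B_+^{\otimes3})_d.$$
The extensions of $B$ are the factorizations of the map $\omega':C'\to K'$ prescribed by the bialgebra axiom. The functor $\mathcal Q_d$ sends the extension $X$ to a factorization of $\omega'$ through $X\oplus S$.

**Identification of the functor.** Take the extension $X=C$, and let $\mathfrak n\in\mathsf L$ extend it. Then $\mathrm H_1(\mathfrak n,\mathbb C)$ and $\mathrm H_2(\mathfrak n,\mathbb C)$ vanish in height $d$. By (3), so do $\operatorname{Tor}_1$ and $\operatorname{Tor}_2$ of $H(\mathfrak n)$ with trivial coefficients. These are the cokernel and kernel of the product map $C'\to C\oplus S$. So this map is bijective.

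Likewise, take $X=K$ and use the second isomorphism in (3). This shows that the reduced coproduct $K\oplus S\to K'$ is bijective. By Lemma 11, both bijections are natural in $\mathfrak t$.

For an arbitrary extension $X$, the maps $C\to X\to K$ are morphisms of extensions. Applying Lemma 11 to them shows that $\mathcal Q_d$ sends $X$ to the factorization
$$C\oplus S\longrightarrow X\oplus S\longrightarrow K\oplus S\tag{11}$$
obtained by adding $\mathrm{id}_S$ to both arrows. In particular, $\omega'=\omega\oplus\mathrm{id}_S$.

**Essential surjectivity.** Let $C\oplus S\to Y\to K\oplus S$ be any factorization of $\omega\oplus\mathrm{id}_S$. Put $X=\ker(Y\to S)$. Then $Y=X\oplus S$, and the factorization has the form (11). Together with the induction hypothesis, this shows that $\mathcal Q_d$ is essentially surjective.

**Fullness.** Let $\psi:\mathcal Q_d(\mathfrak t_1\oplus X_1)\to\mathcal Q_d(\mathfrak t_2\oplus X_2)$ be a morphism. By induction, its truncation is $\mathcal Q_{d-1}(\phi)$ for some $\phi:\mathfrak t_1\to\mathfrak t_2$.

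Consider $\psi_d:X_1\oplus S_1\to X_2\oplus S_2$. Compatibility with the first arrows of (11) shows that $\psi_d$ maps $S_1$ to $S_2$ by $\operatorname{Sym}\phi$. Compatibility with the second arrows shows that it maps $X_1$ into $X_2$. The resulting map $X_1\to X_2$ commutes with the maps from the $C_i$ and to the $K_i$. It therefore extends $\phi$ to a morphism in $\mathsf L_d$ whose image is $\psi$.

This completes the induction. The objects, isomorphisms and morphisms constructed at step $d$ extend those of step $d-1$. Taking their unions proves Theorem C. ∎
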